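\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,total={6.5in,9.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sech}{\operatorname{sech}}

\title{Subpolynomial Growth of Sobolev Norms for Nonlinear Schr\"odinger Equations on Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a solution of an energy-subcritical polynomial Schr\"odinger equation on $\R^2$ or $\R^3$ stays bounded in $H^1$, then its higher Sobolev norms grow more slowly than any power of time. The same holds on $\R$ when there is no cubic term. No sign, smallness or symmetry condition is needed, and Hartree terms and localized time-dependent potentials are allowed. Without external potential, the $H^s$ norm is $O\big(e^{c(s-1)\sqrt{\log t}}\big)$. An almost linear light cone for large solutions follows.
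\end{abstract}

\section{Introduction}

We study the nonlinear Schr\"odinger equation
\begin{equation}\label{eq:nls}
\begin{cases}
i\partial_tu=-\Delta u+V_t[u]\,u,\qquad V_t[u]:=W_t+\displaystyle\sum_{k}\nu_k*|u|^{2k},\\
u(0)=u_0,
\end{cases}
\end{equation}
on $\R^d$. The external potential $W_t$ is real, and $t\mapsto W_t$ is continuous and bounded with values in the Schwartz class. Each $\nu_k$ is a finite real Borel measure. The choice $\nu_k=c_k\delta_0$ gives a power nonlinearity of either sign, and $\nu_1=w(x)\,dx$ gives a Hartree term. The integer $k$ ranges over
\begin{equation}\label{eq:range}
2\le k\le m\ \text{ if }d=1,\qquad 1\le k\le m\ \text{ if }d=2,\qquad k=m=1\ \text{ if }d=3,
\end{equation}
with $m$ arbitrary for $d\le2$. Every energy-subcritical, gauge-invariant polynomial nonlinearity in dimension $d\ge2$ is of this form.

The question we address is how fast a solution that is bounded in $H^1$ can move its energy to high frequencies. This transfer is measured by the growth of $\|u(t)\|_{H^s}$ for $s>1$.

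The question has a long history. Iterating the local theory gives an exponential bound, which Bourgain \cite{B96} and Staffilani \cite{St} improved to a polynomial one. The exponent was lowered in \cite{CDKS} for the cubic equation on $\R^2$. Sohinger \cite{So1,So2} treated Schr\"odinger and Hartree equations on $\R$ and $\R^2$. See also \cite{PTV} for the method of modified energies, and \cite{KRS} for recent bounds on fractional equations in $\R^2$ and $\R^3$. Bourgain asked whether the true growth is slower than every power of $t$ \cite{B00,B04}, and he obtained such bounds for linear equations with smooth time-dependent potentials \cite{B99,B03}. His question is most often studied on tori, where infinite cascades can occur \cite{Ch}. On $\R^d$ it is settled for solutions that scatter and for the integrable equation. However, an attractive nonlinearity or a potential well creates solitary waves, and then scattering fails. Tao's results \cite{T1,T2} describe the non-radiating part of certain such solutions, but only up to errors that are small in $H^1$. To our knowledge, all previous bounds for general large solutions in this regime are polynomial.

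Our main result answers the question for \eqref{eq:nls}. By a solution on an interval $I$ we mean a function $u\in C(I;H^1)$ satisfying the equation in $H^{-1}$.

\begin{theo}\label{th:main}
Assume \eqref{eq:range}, and let $s\ge1$, $E>0$ and $\varepsilon>0$. There is $C>0$ such that every solution of \eqref{eq:nls} on an interval $[0,t]$, with $u_0\in H^s$ and $\sup_{\tau\le t}\|u(\tau)\|_{H^1}\le E$, satisfies
\begin{equation}\label{eq:main}
\|u(t)\|_{H^s}\le C\big(\|u_0\|_{H^s}+\langle t\rangle^{\varepsilon}\big).
\end{equation}
If $W=0$, then, with $c$ depending only on $d$ and $m$,
\begin{equation}\label{eq:main0}
\|u(t)\|_{H^s}\le C\Big(\|u_0\|_{H^s}+e^{c(s-1)\sqrt{\log(3+t)}}\Big).
\end{equation}
\end{theo}

\begin{rem}\label{rk:sharp}
The constant $C$ depends on $W$ only through bounds on its Schwartz seminorms. With this uniformity \eqref{eq:main} is optimal: $\langle t\rangle^\varepsilon$ cannot be replaced by any fixed subpolynomial function. This is shown in Appendix~\ref{app:sharp}. We make no such claim for \eqref{eq:main0}.
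\end{rem}

The proof involves a weighted estimate resembling the one used by Breteaux, Faupin and Grasselli \cite{BFG}, after Sigal and Wu \cite{SW}, to obtain the light cone of a pseudo-relativistic particle. One conjugates the evolution by an exponential weight that depends on a single coordinate $n\cdot x$. Only the imaginary part of the conjugated kinetic energy contributes, and a real potential drops out whatever its size or time dependence. For the Laplacian, if $i\partial_tv+\Delta v=F$ and $\ell(t,x)$ is real, bounded and Lipschitz, the computation reads
\begin{equation}\label{eq:conj}
\frac{d}{dt}\int e^{\ell}|v|^2=\int e^{\ell}\Big(\partial_t\ell\,|v|^2+2\nabla\ell\cdot\im(\bar v\nabla v)+2\im(\bar vF)\Big).
\end{equation}
We use the underlying local mass identity twice. First, it shows that the mass at frequencies below $K$ crosses hyperplanes at speed $O(K)$, however complicated its own dynamics, up to an error quadratic in the high frequencies. Second, we take for $\ell(t,x)$ the amount of this slow mass in the half-space $\{y: n\cdot y<n\cdot x\}$, and for $v$ a much faster wave moving in the direction $n$. The right side of \eqref{eq:conj} is then coercive: the fast wave overtakes each piece of slow mass only once. As a result, control of the frequencies above $K$ for a time $\tau$ gives control above a fixed multiple of $K$ for the time $K^{1/12}\tau$. Iterating this step proves the theorem.

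The second estimate is of interaction Morawetz type \cite{CKSTT}. Its closest relatives are the bilinear virial identities of Planchon and Vega \cite{PV}, and their use by Dodson \cite{Do} in long-time Strichartz estimates for almost periodic solutions, from which we also borrow the induction on frequency. The weight is in the spirit of those of Doi \cite{Doi} and Alinhac \cite{Al}. The new point is that the argument closes for every solution bounded in $H^1$, without compactness or a sign condition.

Theorem~\ref{th:main} yields a maximal velocity estimate. For the Hartree equation, a linear light cone was obtained for a class of small data in \cite{AFPS}. The following bound has no restriction on the size of the solution.

\begin{cor}\label{cor:cone}
Assume \eqref{eq:range}. Let $u$ be a solution on $[0,\infty)$ that is bounded in $H^1$, with $u_0\in H^s$ for an integer $s\ge1$. For every $\varepsilon>0$ there is $C>0$ such that, if $u_0$ vanishes outside $X$ and $Y$ is any Borel set,
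\[
\forall t\ge0,\qquad \|\mathbf 1_Yu(t)\|_{L^2}\le C\,\frac{\langle t\rangle^{s+\varepsilon}}{\langle\dist(X,Y)\rangle^{s}}.
\]
In particular, if $u_0\in C_0^\infty$, the mass in $\{|x|\ge t^{1+\varepsilon}\}$ decays faster than any power of $t$.
\end{cor}

These results assume a bound in $H^1$. We record two standard situations in which it holds for all data.

\begin{prop}\label{prop:global}
Assume \eqref{eq:range}, that $W$ does not depend on time, and that either
\begin{enumerate}
\item $\nu_k=c_k\delta_0$ for all $k$, with $c_m>0$, or
\item $d\in\{2,3\}$, $m=1$ and $\nu_1=w\,dx$ with $w\in L^1\cap L^2$ even.
\end{enumerate}
Then every $u_0\in H^1$ generates a unique global solution, and it is bounded in $H^1$.
\end{prop}

Thus \eqref{eq:main} holds for all $H^s$ data for the cubic-quintic equation on $\R^2$, for the defocusing cubic equation with a potential well on $\R^2$ and $\R^3$, and for the attractive Yukawa--Hartree equation on $\R^3$.

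\begin{rem}
We do not treat a cubic term in dimension one, long-range kernels such as the Coulomb potential, or energy-critical terms. The proof uses the escape of fast waves to infinity and does not apply on tori.
\end{rem}

\paragraph{Organisation of the Paper.}
Section~\ref{sec:notation} defines the norms and fixes the constants. Theorem~\ref{th:main} and Corollary~\ref{cor:cone} are proved in Section~\ref{sec:growth}. The only non-elementary tools there are the one-dimensional Strichartz estimates and the Christ--Kiselev lemma. Section~\ref{sec:global} proves Proposition~\ref{prop:global}, and Appendix~\ref{app:sharp} justifies Remark~\ref{rk:sharp}.

\section{Notations and Definitions}\label{sec:notation}

We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $v^z(t,x)=v(t,x+z)$. The \emph{spectrum} of $v$ is the support of its Fourier transform in $x$. An \emph{average of translates} of $v$ is a function $\mu*v$, where $\mu$ is a complex measure of total variation $\lesssim1$.

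The letters $K,L,M,N$ denote powers of $2$ that are at least $1$. Fix a real radial $\chi\in C_0^\infty(\{|\xi|<2\})$ equal to $1$ on $\{|\xi|\le1\}$. Set
\[
P_{\le N}=\chi(-i\nabla/N),\qquad P_N=P_{\le N}-P_{\le N/2}\quad(N\ge2),
\]
and $v_{\le N}=P_{\le N}v$, $v_{>N}=v-v_{\le N}$, $v_N=P_Nv$. These three functions are averages of translates of $v$. Let $k_K$ be the convolution kernel of $\nabla P_{\le2K}$, and fix $C_0\ge1$ with $\|k_K\|_{L^1}\le C_0K$. We also fix powers of $2$
\[
a\ge8(2m+1),\qquad \Gamma\ge48C_0,\qquad b=\Gamma a^2,\qquad \gamma=ab,
\]
depending only on $d$ and $m$.

From now on, $u$ is a solution on $[0,t_*]$ with $\sup\|u(t)\|_{H^1}\le E$. We put $f(u)=V_t[u]u$ and
\[
T=t_*+3,\qquad \Lambda_N=\log(N^2T),\qquad \alpha=s+1+2s/\varepsilon .
\]
We set $\beta=0$ if $W=0$, and $\beta=1$ otherwise. Constants in $\lesssim$ may depend on $d,m,s,\varepsilon,E$, the measures $\nu_k$ and the seminorms of $W$. They do not depend on $u$, on $T$, on frequencies or on time intervals. Sobolev's inequality gives $f(u)\in C([0,t_*];L^2)$, so $u_N$ and $u_{\le N}$ are $C^1$ in time with values in $L^2$.

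Let $J=[t_0,t_1]\subset[0,t_*]$. Mixed norms $L^qL^r=L^q_tL^r_x$ are taken on $J\times\R^d$. Set $(q,r)=(4,\infty)$, $(2,\infty)$, $(2,6)$ for $d=1,2,3$ respectively, and
\[
U=\langle x\rangle^{-2}+|u|^2\quad(d=1),\qquad U=\langle x\rangle^{-2}+|u|\quad(d=2,3).
\]
Note that $|W|\lesssim\langle x\rangle^{-4}\le U^2$.

We use a Strichartz norm, a bilinear norm and their sum:
\[
\|v\|_S=\|v\|_{L^\infty L^2}+\|v\|_{L^qL^r},\qquad \|v\|_B=\sup_{z\in\R^d}\|U^zv\|_{L^2L^2},\qquad \|v\|_X=\|v\|_S+\|v\|_B .
\]
All three are translation invariant, so taking averages of translates is bounded for them. If $d\ge2$, then $\frac1r+\frac1d=\frac12$ and $\|U\|_{L^\infty L^d}\lesssim1$, so $\|v\|_B\lesssim\|v\|_S$. If $d=1$, then $u$ is bounded and $\|v\|_B\lesssim|J|^{1/2}\|v\|_S$.

The size of the frequencies above $K\ge2$ is measured by
\[
Z_J(K)=\beta TK^{-\alpha}+\sum_{M\ge K}\|u_M\|_X .
\]
This quantity is nonincreasing in $K$ and subadditive when $J$ is split into subintervals.

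\section{Growth Estimates}\label{sec:growth}

We begin with a Strichartz estimate. The endpoint exponents cost only a logarithm at a fixed frequency.

\begin{lemma}\label{lm:str}
Suppose $i\partial_tv+\Delta v=F_1+F_2$ on $J$, where $v,F_1,F_2$ have spectrum in $\{|\xi|\le2N\}$. Then
\begin{equation}\label{eq:str}
\|v\|_S\lesssim\Lambda_N\big(\|v(t_0)\|_{L^2}+\|F_1\|_{L^{q'}L^{r'}}+\|F_2\|_{L^1L^2}\big).
\end{equation}
For $d=1$ the factor $\Lambda_N$ can be omitted. Moreover, if $|J|\le1$ and $N\ge2$, then
\begin{equation}\label{eq:unit}
\|u_N\|_X\lesssim\Lambda_NN^{-1}.
\end{equation}
In particular, $Z_J(K)$ is finite for every $J$.
\end{lemma}

\begin{proof}
For $d=1$, \eqref{eq:str} is the usual Strichartz estimate \cite[Chapter 2]{Ca}. For $d=2,3$, the dispersive estimate and Bernstein's inequality give
\[
\|e^{it\Delta}P_{\le2N}\|_{L^{r'}\to L^r}\lesssim\min(N^2,|t|^{-1}).
\]
The integral of the right side over $[-T,T]$ is $\lesssim\Lambda_N$. Young's inequality in time therefore bounds the Duhamel operator, retarded or not, from $L^2L^{r'}$ to $L^2L^r$ with norm $\lesssim\Lambda_N$. The remaining parts of \eqref{eq:str} follow by the $TT^*$ argument and Minkowski's inequality.

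H\"older's and Sobolev's inequalities give $\|\nabla f(u)\|_{L^{r'}}\lesssim1$. Hence $\|P_Nf(u)\|_{L^{r'}}\lesssim N^{-1}$. Since also $\|u_N(t_0)\|_{L^2}\lesssim N^{-1}$, we obtain \eqref{eq:unit}.
\end{proof}

The next lemma says that the nonlinearity at frequency $N$ contains a factor of frequency $\gtrsim N$.

\begin{lemma}\label{lm:structure}
Let $N\ge a$ and $h=u_{>N/a}$. Then
\[
P_Nf(u)=\int P_N\Phi_\omega\,d\mu(\omega)+F_2,\qquad\|F_2\|_{L^1L^2}\lesssim\beta TN^{-\alpha-1},
\]
where $\mu$ has total variation $\lesssim1$ and, uniformly in $\omega$:
\begin{enumerate}
\item if $d\ge2$, then $\|\Phi_\omega\|_{L^2L^{r'}}\lesssim\|h\|_B$;
\item if $d=1$, then $\Phi_\omega=(U^{z_1}+U^{z_2})G_\omega$, with $z_1,z_2$ depending on $\omega$ and $\|G_\omega\|_{L^2L^2}\lesssim\|h\|_B$.
\end{enumerate}
Consequently, for every function $\phi$,
\begin{equation}\label{eq:pairing}
\|\phi\,P_Nf(u)\|_{L^1L^1}\lesssim\|\phi\|_X\big(\|h\|_B+\beta TN^{-\alpha-1}\big).
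\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=u_{\le N/a}$. The spectrum of $f(\zeta)-W_{>N/a}\,\zeta$ lies in $\{|\xi|\le2(2m+1)N/a\le N/4\}$. Thus
\[
P_Nf(u)=P_N\big(f(u)-f(\zeta)\big)+F_2,\qquad F_2=P_N(W_{>N/a}\,\zeta).
\]
The bound on $F_2$ holds because $W$ is a Schwartz function.

Telescope the difference $f(u)-f(\zeta)$, and write each $\zeta$ as an average of translates of $u$. The difference becomes an integral of terms $\Phi_\omega$. Each is either $Wh$ or, up to complex conjugations, a product of $2k$ translates of $u$ and one translate of $h$.

If $d\ge2$, we put one factor $u$ together with $h$ in $L^2L^2$. The other $2k-1$ factors go into $L^\infty L^d$, because $H^1\subset L^{(2k-1)d}$. If $d=1$, there are at least four factors $u$. Each pair satisfies $|u^{z}u^{z'}|\le U^z+U^{z'}$, and any further factors are bounded. The term $Wh$ is treated in the same way, using $|W|\lesssim\langle x\rangle^{-4}$. Finally, \eqref{eq:pairing} follows from H\"older's inequality and translation invariance.
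\end{proof}

We now consider the slow mass. Fix a Schwartz function $\kappa_0\ge0$ with integral $1$ and spectrum in the unit ball. For $K\ge2a^2$, put
\[
K_1=K/a,\qquad K_2=K/a^2,\qquad \kappa(x)=K_2^d\kappa_0(K_2x),\qquad \rho=\kappa*|u_{\le K}|^2 .
\]
The following lemma is the maximal velocity bound for $\rho$, in differential form.

\begin{lemma}\label{lm:slow}
We have $\partial_t\rho+\operatorname{div}j=\sigma$, where
\[
|j|\le\mu_K*\rho,\qquad\|\sigma\|_{L^1L^1}\lesssim Z_J(K_2)^2 ,
\]
and $\mu_K$ is a positive, time-independent measure of mass at most $2C_0K$.
\end{lemma}

\begin{proof}
Let $\zeta=u_{\le K}$. The identity holds with
\[
j=2\kappa*\im(\bar\zeta\nabla\zeta),\qquad\sigma=2\kappa*\im\big(\bar\zeta\,P_{\le K}f(u)\big).
\]
Since $\nabla\zeta=k_K*\zeta$, we have $|\nabla\zeta|^2\le C_0K\,|k_K|*|\zeta|^2$. Hence
\[
2|\zeta||\nabla\zeta|\le C_0K|\zeta|^2+|k_K|*|\zeta|^2 ,
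\]
which gives the bound on $j$.

In $\sigma$ we replace $W$ by $W_{\le K_2}$. The error in $L^1L^1$ is $\lesssim\beta TK_2^{-2\alpha}\le Z_J(K_2)^2$. What remains is a sum of multilinear expressions in $u$ and $\bar u$, of degree at most $2m+2$. Expand it using
\[
u=u^{(0)}+u^{(1)}+u^{(2)},\qquad u^{(0)}=u_{\le K_2},\quad u^{(1)}=u_{>K_2}-u_{>K_1},\quad u^{(2)}=u_{>K_1}.
\]

The terms without $u^{(2)}$ add up to the same expression evaluated at $\phi=u_{\le K_1}$. As $2(2m+1)K_1\le K$, both operators $P_{\le K}$ then act as the identity. We get $2\kappa*\im(\bar\phi\,\widetilde V\phi)$ with a real potential $\widetilde V$, and this vanishes.

Consider a term with one factor $u^{(2)}$ and all other factors $u^{(0)}$. Before convolution with $\kappa$, its spectrum lies in
\[
|\xi|\ge K_1-2(2m+1)K_2>K_2 .
\]
The convolution therefore annihilates it.

Every other term contains two factors from $\{u^{(1)},u^{(2)}\}$, each of $X$ norm $\lesssim Z_J(K_2)$. The rest of the term is an average of translates of $W$, or a product of $2k$ averages of translates of $u$. If $d\ge2$, we put the two factors in $L^2L^r$ and the rest in $L^\infty L^{d/2}$, using $H^1\subset L^{kd}$. If $d=1$, the rest is bounded by an average of products $U^zU^{z'}$, and we use the $B$ norm twice. In both cases the term is $\lesssim Z_J(K_2)^2$ in $L^1L^1$.
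\end{proof}

The main estimate comes from using the slow mass as an exponential weight. Its constant does not depend on the length of $J$.

\begin{lemma}\label{lm:weight}
Let $N\ge b^2$ and $Z=Z_J(N/b)$. Let $v\in C^1(J;L^2)$ have spectrum in $\{N/2\le|\xi|\le2N\}$, and set $F=i\partial_tv+\Delta v$. Then
\[
\|v\|_B\lesssim N^{-1/6}\Big((1+Z)\|v\|_S+\sup_z\|v^zF\|_{L^1L^1}^{1/2}\Big)+Z^2\|v\|_S .
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lm:slow} with $K=N/\Gamma$, so that $K_2=N/b$. A smooth partition of unity at scale $K$ splits $v$ and $F$ into $O(\Gamma^d)$ averages of translates. We may thus assume that $v$ has spectrum in a ball $\{|\xi-\xi_0|\le2K\}$ with $|\xi_0|\ge N/4$. With $n=\xi_0/|\xi_0|$, we then have
\begin{equation}\label{eq:band}
n\cdot\nabla v=i|\xi_0|v+\tilde k*v,\qquad \tilde k(x)=e^{i\xi_0\cdot x}\,n\cdot k_K(x),\qquad\|\tilde k\|_{L^1}\le C_0K .
\end{equation}

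\emph{Step 1: the weight.} For $y\in\R$, define
\[
R(t,y)=\langle y\rangle^{-2}+\int_{\{n\cdot x=y\}}\rho(t,x)\,d\mathcal H^{d-1}(x).
\]
The function $\rho$ is $C^1$ in time with values in $W^{1,1}$, so $R$ is bounded. Also $\int R\,dy\le A$ for a constant $A\lesssim1$. Introduce the translation-invariant seminorm
\[
\mathcal B(v)^2=\sup_{y_0\in\R}\int_J\int R(t,n\cdot x+y_0)\,|v|^2\,dx\,dt ,
\]
which is finite. For a fixed $y_0$, let
\[
\ell(t,x)=A^{-1}\int_{-\infty}^{n\cdot x+y_0}R(t,y)\,dy\in[0,1].
\]
Then $A\nabla\ell=R\,n$, with $R$ evaluated at $n\cdot x+y_0$. Integrating the conservation law of Lemma~\ref{lm:slow} over a half-space gives
\[
A\,|\partial_t\ell|\le(\tilde\mu_K*R)(t,n\cdot x+y_0)+\|\sigma(t)\|_{L^1},
\]
where $\tilde\mu_K$ is the image of $\mu_K$ under $x\mapsto n\cdot x$. Hence
\[
A\int_J\int|\partial_t\ell|\,|v|^2\le2C_0K\,\mathcal B(v)^2+CZ^2\|v\|_S^2 .
\]
By \eqref{eq:band},
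\[
2A\,\nabla\ell\cdot\im(\bar v\nabla v)\ge\tfrac N2R|v|^2-2R\,|v|\,|\tilde k*v| ,
\]
and $\mathcal B(\tilde k*v)\le C_0K\mathcal B(v)$ by Minkowski's inequality.

Integrate \eqref{eq:conj} over $J$, use $1\le e^\ell\le3$, and take the supremum over $y_0$. We find
\[
\tfrac N2\,\mathcal B(v)^2\le12C_0K\,\mathcal B(v)^2+C(1+Z^2)\|v\|_S^2+C\|vF\|_{L^1L^1}.
\]
Since $12C_0K\le N/4$, the first term on the right is absorbed, and
\begin{equation}\label{eq:B}
\mathcal B(v)\lesssim N^{-1/2}\Big((1+Z)\|v\|_S+\|vF\|_{L^1L^1}^{1/2}\Big).
\end{equation}

\emph{Step 2: from $\mathcal B$ to the $B$ norm.} Let $L\le K_2$ and $w_L(x)=\langle L\,n\cdot x\rangle^{-2}$. The kernel of $P_{\le L}$ is $\lesssim L^dw_L$. Peetre's inequality gives $w_L\lesssim\kappa*w_L$. Since $u_{\le L}=P_{\le L}u_{\le K}$, the Cauchy--Schwarz inequality yields
\[
|u_{\le L}(t,x)|^2\lesssim L^d\,(w_L*\rho)(t,x)\le L^d\int_\R\langle Ly\rangle^{-2}R(t,n\cdot x-y)\,dy .
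\]
We also have $\langle x\rangle^{-4}\le R(t,n\cdot x)$. Therefore
\begin{equation}\label{eq:low}
\sup_z\big\|\big(\langle\cdot\rangle^{-2}+|u_{\le L}|\big)^z\,v\big\|_{L^2L^2}\lesssim L^{(d-1)/2}\,\mathcal B(v).
\end{equation}

If $d\ge2$, take $L$ to be the largest power of $2$ not exceeding $N^{1/3}$. It is at most $K_2$, since $N\ge b^2$. Then $L^{(d-1)/2}N^{-1/2}\le N^{-1/6}$. By Bernstein's inequality and the $H^1$ bound,
\[
\|u_{>L}^z\,v\|_{L^2L^2}\le\|u_{>L}\|_{L^\infty L^d}\|v\|_{L^2L^r}\lesssim L^{-1/2}\|v\|_S\lesssim N^{-1/6}\|v\|_S .
\]
If $d=1$, take $L=K_2$. Then $|u|^2\lesssim|u_{\le L}|+|u_{>L}|^2$, and
\[
\big\||u_{>L}^z|^2v\big\|_{L^2L^2}\le\|u_{>L}\|_{L^4L^\infty}^2\|v\|_{L^\infty L^2}\le Z^2\|v\|_S .
\]
In both cases \eqref{eq:B} and \eqref{eq:low} complete the proof.
\end{proof}

Combining these lemmata, we compare $u_N$ with a free wave.

\begin{lemma}\label{lm:step}
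Let $N\ge ab^2$, and suppose that $Z:=Z_J(N/\gamma)\le1$. Then
\[
\big\|u_N-e^{i(t-t_0)\Delta}u_N(t_0)\big\|_S+\|u_N\|_B\lesssim\Lambda_N\big(N^{-1/6}+Z^2\big)Z .
\]
\end{lemma}

\begin{proof}
Let $M>N/a$. By \eqref{eq:pairing}, $\sup_z\|u_M^zP_Mf(u)\|_{L^1L^1}\lesssim Z^2$. Since $M\ge b^2$ and $M/b\ge N/\gamma$, Lemma~\ref{lm:weight} gives
\[
\|u_M\|_B\lesssim M^{-1/6}Z+Z^2\|u_M\|_S .
\]
Summing over $M$, we obtain for $h=u_{>N/a}$
\[
\|u_N\|_B+\|h\|_B\lesssim(N^{-1/6}+Z^2)Z .
\]
Also $\beta TN^{-\alpha-1}\le N^{-1}Z$. For $d\ge2$, the claim now follows from Lemmata~\ref{lm:str} and~\ref{lm:structure}.

For $d=1$, we must estimate the Duhamel integral of $P_N(U^zG)$ with $G\in L^2L^2$. Lemma~\ref{lm:weight} with $F=0$ gives $\|e^{it\Delta}P_N\psi\|_B\lesssim\|\psi\|_{L^2}$. By duality, uniformly in $z$,
\[
\Big\|\int_Je^{-i\tau\Delta}P_N(U^zG)\,d\tau\Big\|_{L^2}\lesssim\|G\|_{L^2L^2}.
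\]
Applied to truncations of $G$ in time, this bounds the Duhamel integral in $L^\infty L^2$. It also shows that
\[
G\mapsto\int_Je^{i(t-\tau)\Delta}P_N(U^zG)\,d\tau
\]
is bounded from $L^2L^2$ to $L^4L^\infty$. The Christ--Kiselev lemma \cite{CK} states that restricting a bounded integral operator $L^p_t\to L^q_t$ to $\tau<t$ increases its norm at most by a constant factor if $p<q$. As $2<4$, the Duhamel integral is $\lesssim\|G\|_{L^2L^2}$ in $S$. We conclude with Lemma~\ref{lm:structure}, using \eqref{eq:str} for $F_2$.
\end{proof}

We now induct on the length of the time interval. Let $C_1$ be a large constant, with the same dependence as the implicit constants. Let $K_0$ be the smallest power of $2$ such that
\[
K_0\ge C_1\max\big(e^{\sqrt{\log T}},\ \beta T^{\varepsilon/(2s)}\big).
\]
For $N\ge K_0$ we have $\log T\le(\log N)^2$, and so
\begin{equation}\label{eq:K0}
\Lambda_N\lesssim N^{1/24},\qquad\beta TN^{-\alpha}\le N^{-s-1}.
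\end{equation}

\begin{lemma}\label{lm:induction}
Let $K_*=\gamma^{\lceil12\sqrt{\log T}\,\rceil}K_0$. If $C_1$ is large enough, then
\[
Z_{[0,t_*]}(M)\le M^{-1/2}\qquad\text{for all }M\ge K_* .
\]
\end{lemma}

\begin{proof}
Say that $\mathcal P(K,\tau)$ holds if $Z_J(M)\le M^{-1/2}$ for all $M\ge K$ and all $J\subset[0,t_*]$ with $|J|\le\tau$. By \eqref{eq:unit} and \eqref{eq:K0}, $\mathcal P(K_0,1)$ holds for large $C_1$. We claim that for $K\ge K_0$,
\begin{equation}\label{eq:ind}
\mathcal P(K,\tau)\ \Longrightarrow\ \mathcal P(\gamma K,K^{1/12}\tau).
\end{equation}

Let $|J|\le K^{1/12}\tau$, and split $J$ into at most $2K^{1/12}$ intervals of length at most $\tau$. For $M\ge K$, subadditivity gives
\[
Z_J(M)\le2K^{1/12}M^{-1/2}\le2M^{-5/12}\le1 .
\]
For $N\ge\gamma K$, Lemma~\ref{lm:step} and \eqref{eq:str} then yield
\[
\|u_N\|_X\lesssim N^{1/24}\big(N^{-1}+N^{-1/6}N^{-5/12}\big)\lesssim N^{-13/24}.
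\]
Hence $Z_J(N)\le CN^{-13/24}$, with $C$ independent of $K$, $\tau$ and $C_1$. This is at most $N^{-1/2}$ if $C_1$ is large, which proves \eqref{eq:ind}.

After $\lceil12\sqrt{\log T}\,\rceil$ applications of \eqref{eq:ind}, the admissible length is at least $K_0^{\sqrt{\log T}}\ge T$.
\end{proof}

With the whole time interval under control, the estimate of Lemma~\ref{lm:step} becomes linear and carries the regularity of the data.

\begin{proof}[Proof of Theorem~\ref{th:main}]
Take $J=[0,t_*]$, and write $Z=Z_J$ and $D=1+\|u_0\|_{H^s}$. For $N\ge\gamma K_*$, Lemmata~\ref{lm:step} and~\ref{lm:induction} give
\begin{equation}\label{eq:lin}
\|u_N-e^{it\Delta}P_Nu_0\|_S+\|u_N\|_B\lesssim N^{-1/8}Z(N/\gamma).
\end{equation}
Add the free wave, estimated by \eqref{eq:str}, and sum over frequencies. Using \eqref{eq:K0}, we get
\[
Z(N)\lesssim DN^{-s+1/24}+N^{-1/8}Z(N/\gamma).
\]
Set $y(N)=N^{s-1/24}Z(N)$. If $C_1$ is large, then $K_*^{-1/9}\le\frac12$ and
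\[
y(N)\le CD+K_*^{-1/9}\,y(N/\gamma)\qquad(N\ge\gamma K_*).
\]
For $K_*\le N<\gamma K_*$ we have $y(N)\lesssim K_*^s$. Iterating down to this range shows that $y(N)\lesssim D$ for all $N\ge\gamma^{\lceil9s\rceil}K_*$.

Put $\bar K=\gamma^{\lceil9s\rceil+1}K_*$. Inserting the last bound in \eqref{eq:lin} gives
\[
\|P_N(u(t_*)-e^{it_*\Delta}u_0)\|_{L^2}\lesssim DN^{-s-1/12}\qquad(N\ge\bar K).
\]
The frequencies below $\bar K$ are controlled by the $H^1$ bound. Therefore
\[
\|u(t_*)\|_{H^s}\lesssim D+\bar K^{s-1}.
\]
If $W=0$, then $\bar K\lesssim e^{c\sqrt{\log T}}$ with $c=1+12\log\gamma$, which proves \eqref{eq:main0}. In general $\bar K\lesssim T^{\varepsilon/s}$, which proves \eqref{eq:main}.
\end{proof}

The light cone estimate follows from one more application of \eqref{eq:conj}.

\begin{proof}[Proof of Corollary~\ref{cor:cone}]
Let $\delta=\dist(X,Y)$ and $\phi(x)=1+\min(\delta,\dist(x,X))$. This weight is bounded and satisfies $|\nabla\phi|\le1\le\phi$. For $0\le j\le s$, set
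\[
b_j(t)=\sum_{|\eta|\le j}\|\phi^{s-j}\partial^\eta u(t)\|_{L^2}.
\]
Integration by parts and the Cauchy--Schwarz inequality give $b_j^2\lesssim b_{j-1}b_{j+1}$ for $1\le j\le s-1$. Hence
\[
b_1\lesssim b_0^{1-1/s}\,\|u\|_{H^s}^{1/s}.
\]
Apply \eqref{eq:conj} to $u$ with $\ell=2s\log\phi$. The real potential drops out, and $\frac d{dt}b_0^2\lesssim b_0b_1$. Since $b_0(0)=\|u_0\|_{L^2}$, integration gives
\[
b_0(t)\lesssim\langle t\rangle^s\sup_{\tau\le t}\|u(\tau)\|_{H^s}.
\]
As $\phi=1+\delta$ on $Y$, Theorem~\ref{th:main} gives the stated bound. The last assertion follows by taking $s$ large.
\end{proof}

\section{Global bounded solutions}\label{sec:global}

We use the classical $H^1$ theory \cite[Chapters 3 and 4]{Ca}. For the nonlinearities of Proposition~\ref{prop:global}, it states that every $u_0\in H^1$ generates a unique maximal solution, which is global if its $H^1$ norm stays bounded. This solution conserves the mass and the energy
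\[
\mathcal E(u)=\int|\nabla u|^2+W|u|^2+\sum_k\frac1{k+1}\big(\nu_k*|u|^{2k}\big)|u|^2 .
\]

\begin{proof}[Proof of Proposition~\ref{prop:global}]
In the first case, $\sum_k\frac{c_k}{k+1}\lambda^{k+1}\ge-C\lambda$ for all $\lambda\ge0$. Hence $\|\nabla u\|_{L^2}^2\le\mathcal E(u)+C\|u\|_{L^2}^2$.

In the second case, the Young and Gagliardo--Nirenberg inequalities give
\[
\Big|\int(w*|u|^2)|u|^2\Big|\le\|w\|_{L^2}\|u\|_{L^{8/3}}^4\le C\|u\|_{L^2}^{4-d/2}\|\nabla u\|_{L^2}^{d/2},
\]
and $d/2<2$. In both cases the conservation laws bound the $H^1$ norm.
\end{proof}

\appendix
\section{Sharpness of the growth estimate}\label{app:sharp}

We take $d=1$ and $\nu_k=0$, and we ionize a bound state by a weak, rapidly oscillating field. Examples of slow growth for linear equations go back to Bourgain \cite{B99,B03}.

\begin{prop}
Let $s>1$, and let $\varphi\ge1$ be a nondecreasing function with $\varphi(t)=O(t^\varepsilon)$ as $t\to\infty$ for every $\varepsilon>0$. There are real potentials $W^{(j)}_t$, bounded in the Schwartz class uniformly in $j$ and $t$, and times $t_j$, such that the solutions with $u_0=\sech x$ satisfy
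\[
\sup_{t\le t_j}\|u^{(j)}(t)\|_{H^1}\le3,\qquad\|u^{(j)}(t_j)\|_{H^s}\ge j\,\varphi(t_j).
\]
\end{prop}

\begin{proof}
Let $H=-\partial_x^2-2\sech^2x$ and $\phi=\sech x$, so that $H\phi=-\phi$ and $H\ge-1$. The function $e_N=e^{iNx}(1+iN^{-1}\tanh x)$ satisfies $He_N=N^2e_N$. Fix a smooth real function $\eta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $j\ge2$ and large $N$, put
\[
\lambda=N^{-j},\qquad\tau=N^{2j-2},\qquad p=2e_N'\eta'+e_N\eta'',
\]
\[
Q_t=2\eta(2t/\tau)\,\phi^{-1}\operatorname{Re}\big(e^{-i(N^2+1)t}p\big),\qquad W_t^{(j)}=-2\sech^2x+\lambda Q_t .
\]
The function $Q_t$ is supported in $[0,1]$, and $\|\partial_x^kQ_t\|_{L^\infty}\le C_kN^{k+1}$. The family $W^{(j)}$ is therefore bounded in the Schwartz class for any choice of $N=N_j$.

Define
\begin{align*}
v&=e^{-iN^2t}e_N(x)\,\eta(x)\,\eta\Big(\frac{2Nt-x}{N\tau}\Big),\\
\tilde v&=-\eta(2t/\tau)\,e^{i(N^2+2)t}(H+N^2+2)^{-1}\bar p .
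\end{align*}
Both vanish at $t=0$. For $t\le\tau$ we have $\|v\|_{L^\infty}\lesssim1$, $\|v\|_{L^2}\lesssim(N\tau)^{1/2}$ and $\|\tilde v\|_{L^2}\lesssim N^{-1}$. Using $|e_N'-iNe_N|=N^{-1}\sech^2x$, we compute
\begin{align*}
(i\partial_t-H)(v+\tilde v)&=\eta(2t/\tau)\big(e^{-iN^2t}p+e^{i(N^2+2)t}\bar p\big)+O_{L^2}(\tau^{-1})\\
&=Q_te^{it}\phi+O_{L^2}(\tau^{-1}).
\end{align*}
Thus $e^{it}\phi+\lambda(v+\tilde v)$ solves the equation up to an error $O_{L^2}(\lambda\tau^{-1}+\lambda^2N)$. Since $\lambda^2N\tau=N^{-1}$, unitarity of the evolution gives, for $t\le\tau$,
\[
g(t):=u^{(j)}(t)-e^{it}\phi=\lambda v(t)+O_{L^2}(N^{-1}),\qquad\|g(t)\|_{L^2}\lesssim N^{-1/2}.
\]

Test $g(\tau)$ against $(N\tau)^{-1/2}e^{iNx}\psi(x/(N\tau))$, where $\psi\in C_0^\infty((\frac12,1))$ is nonnegative and nonzero. The pairing has modulus $\gtrsim N^{-1/2}$, and the test function has $H^{-1}$ norm $\lesssim N^{-1}$. So $\|g(\tau)\|_{H^1}\gtrsim N^{1/2}$.

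For large $N$ there is therefore a first time $t_j\le\tau$ at which $\|g(t_j)\|_{H^1}=1$. Until then $\|u^{(j)}\|_{H^1}\le3$. Interpolation between $L^2$ and $H^s$ gives
\[
\|g(t_j)\|_{H^s}\gtrsim N^{(s-1)/2}.
\]
For fixed $j$ we have $\varphi(t_j)\le\varphi(N^{2j-2})=o(N^{(s-1)/2})$ as $N\to\infty$. It remains to choose $N=N_j$ large enough.
\end{proof}

\end{document}
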